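\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FFF}{\mathcal F}
\newcommand{\HHH}{\mathcal H}
\newcommand{\BBB}{\mathcal B}
\newcommand{\MMM}{\mathcal M}
\newcommand{\UUU}{\mathcal U}
\newcommand{\db}{\overline\partial}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\gr}{\mathbin{\sharp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[A homotopy principle for Kaehler fibrations]
{A homotopy principle for Kaehler fibrations with rationally connected fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

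\begin{document}

\begin{abstract}
Let $X$ be a compact Riemann surface and $\pi:\FFF\to X$ a projective fibration whose general fibre is rationally connected. Let $\Gamma$ be the space of continuous based sections of $\pi$ and $\HHH\subset\Gamma$ the subspace of unobstructed holomorphic sections. We prove that $\HHH\subset\Gamma$ becomes a weak homotopy equivalence in the limit obtained by repeatedly grafting a fixed vertical rational curve. For $\FFF=\PP^1\times Y$ this is the stability property of Cohen, Jones and Segal for the free rational curves on any rationally connected manifold $Y$. It implies the integral Hodge conjecture for one-cycles on $Y$, and that homological and algebraic equivalence agree for them. The same construction proves the weak approximation conjecture of Hassett and Tschinkel. We also determine which holomorphic principal bundles on $X$ carry simple solutions of the vortex equations with rationally connected target.
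\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $X$ be a compact Riemann surface with an area form, $K$ a compact connected Lie group and $E\to X$ a principal $K$-bundle. Let $K$ act by holomorphic isometries on a compact Kaehler manifold $F$, with moment map $\mu$, and put $\FFF=E\times_KF$. Mundet i Riera \cite{Mu} considered the equations
\begin{equation}\label{vortex}
\db_A\Phi=0,\qquad \Lambda F_A+\mu(\Phi)=c
\end{equation}
for a connection $A$ and a section $\Phi$ of $\FFF$. He showed that their solutions attain a topological lower bound of the Yang--Mills--Higgs functional. He also proved a Hitchin--Kobayashi correspondence: the second equation can be solved on the complex gauge orbit of a simple pair exactly when the pair is stable.

The correspondence takes the section as given. It does not tell us in which homotopy classes the lower bound is attained, or how much of the topology of the space of all sections is seen by the minima. These are questions about the first equation. They are substantial even when $K$ is trivial, since they then ask how the holomorphic maps $X\to F$ sit inside the continuous ones.

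\subsection{}
We answer these questions, in the limit of large degree, when $F$ is rationally connected. This includes all Fano manifolds. The fibration need not be associated to a principal bundle, and it may have singular fibres.

There is a vertical rational curve, of class $\beta$, which can be grafted onto any compact family of sections near a base point. On continuous sections this operation is a homotopy equivalence. Theorem \ref{main} says that \emph{after enough graftings any compact family of continuous sections can be deformed into a family of unobstructed holomorphic sections}, and that this holds relative to a subfamily which was holomorphic and unobstructed from the start. So the two spaces of sections have the same stable homotopy type. Theorem \ref{runge} is the corresponding approximation statement.

The number of graftings depends on the family. We do not obtain a range of dimensions in which a single space of holomorphic sections approximates the continuous ones, and we say nothing about obstructed sections.

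\subsection{}
Let $Y$ be any rationally connected projective manifold. In section \ref{cycles} we deduce the following.
\begin{itemize}
\item The spaces of based free rational curves on $Y$ have, in the limit, the homology of $\Omega^2Y$.
\item $H_2(Y;\ZZ)$ is generated by rational curves, so the integral Hodge conjecture holds for one-cycles on $Y$.
\item Homologically trivial one-cycles on $Y$ are algebraically trivial.
\item Smooth projective rationally connected varieties over $\CC(X)$ satisfy weak approximation at all places.
\end{itemize}
In section \ref{vortices} we return to (\ref{vortex}). We find which holomorphic bundles carry simple solutions, and we show that over each of them the solutions stably see the whole topology of the space of sections.

\subsection{}
The comparison of minima with the whole configuration space goes back to Atiyah and Jones \cite{AJ} and to Segal \cite{Se}, who treated maps to $\PP^n$. Segal's theorem was extended to homogeneous, toric and certain almost homogeneous varieties \cite{Ki,Gr,Gu,BHM}, and recently to some del Pezzo surfaces \cite{DLTT}. Several of these results give a range of dimensions. Cohen, Jones and Segal \cite{CJS} asked for which targets the limiting statement holds.

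Voisin proved the integral Hodge conjecture for one-cycles on rationally connected threefolds \cite{Vo1}. In higher dimension she deduced it from the Tate conjecture for surfaces over finite fields \cite{Vo2}. For algebraic equivalence see \cite{TZ1,KT}. Hassett and Tschinkel \cite{HT} conjectured weak approximation and proved it at places of good reduction, and isotrivial families were treated in \cite{TZ2}. Theorem \ref{runge} is the complex case of the tight approximation property of Benoist and Wittenberg \cite{BW}.

The idea of cancelling the error in an equation by many small bubbles is due to Taubes, who used it to find the stable topology of instanton moduli spaces \cite{Ta}. Donaldson \cite{Do} used it to prove a Runge theorem for instantons. Gournay \cite{Go} adapted it to pseudoholomorphic maps, and for product fibrations Theorem \ref{runge} is close to his result. To our knowledge the parametric theorem, the case of singular fibrations and the consequences listed above are new. Our analysis is independent of those papers. We use exact holomorphic models for the bubbles, which reduces the gluing to one contraction estimate in the supremum norm.

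\subsection{}
Section \ref{statement} contains the statements. In section \ref{teeth} we construct the rational curves to be grafted. In section \ref{combs} we describe sections with bubbles by an equation and define grafting. That equation is solved in section \ref{cancel}, and the theorems are proved in section \ref{proofs}. Sections \ref{cycles} and \ref{vortices} give the applications.

\section{Grafting and statement of the theorems}\label{statement}

\subsection{The fibration}
Let $X$ be a compact connected Riemann surface, $\FFF$ a connected projective manifold, and $\pi:\FFF\to X$ a surjective morphism whose general fibre is rationally connected and of positive dimension. We write $T=\ker d\pi$ on the open set where $\pi$ is a submersion. Every holomorphic local section takes values in this set.

A map $\varphi$ from $\PP^1$ to a smooth fibre is \emph{very free} if $\varphi^*T$ is ample, and \emph{free} if $\varphi^*T$ is nef. We use the following facts \cite{KMM,Ca,Ko1}: every smooth fibre is rationally connected and simply connected, and each of its points lies on a very free curve.

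Fix a nonconstant meromorphic function $z$ on $X$. Proposition \ref{family} will provide a nonempty Zariski open set $X^\circ\subset X$ of regular values of $\pi$, at each point of which $z$ is a local coordinate. If $\FFF$ is a product, $z$ and $X^\circ$ can be chosen so that $X^\circ$ contains any given point.

\subsection{Spaces of sections}
Fix $x_0\in X^\circ$ and an effective divisor $D$ whose support $B$ contains $x_0$ and the critical values of $\pi$. At each $b\in B$ fix a germ $\Phi_b$ of holomorphic section. Put
$$y_0=\Phi_{x_0}(x_0),\qquad B'=B\cup(X\setminus X^\circ).$$

\begin{definition}
$\Gamma$ is the space of continuous sections $\Phi$ with $\Phi(b)=\Phi_b(b)$ for all $b\in B$, with the uniform topology. $\HHH\subset\Gamma$ consists of the holomorphic sections which agree with the germs $\Phi_b$ along the subscheme $D$ and satisfy $H^1(X,\Phi^*T(-D))=0$.
\end{definition}

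\subsection{Grafting}
In what follows $(S,S_0)$ denotes a finite CW pair. Grafting is constructed in subsection \ref{defgraft}. On $S_0$ it consists in attaching $N$ vertical rational curves to the section at points near $x_0$ and smoothing the nodes. It has these properties.

\begin{prop}\label{graft}
Each map $f:(S,S_0)\to(\Gamma,\HHH)$ determines homotopy classes of maps of pairs $f\gr N:(S,S_0)\to(\Gamma,\HHH)$, for $N\geq1$. They depend only on the homotopy class of $f$ and are natural in $(S,S_0)$. Furthermore:
\begin{enumerate}
\item $(f\gr N)\gr N'\simeq f\gr(N+N')$;
\item as a map to $\Gamma$, $f\gr1$ is the connected sum of $f$ near $x_0$ with a fixed rational curve in the fibre through $y_0$. In particular $f\mapsto f\gr1$ is a bijection of $[S,\Gamma]$.
\end{enumerate}
\end{prop}

We denote by $\beta\in H_2(\FFF;\ZZ)$ the class of the curve in (2).

\subsection{The theorems}

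\begin{theorem}[Homotopy principle]\label{main}
Let $f:(S,S_0)\to(\Gamma,\HHH)$ be any map. For all sufficiently large $N$, the map $f\gr N$ is homotopic, as a map of pairs, to a map with image in $\HHH$.
\end{theorem}

Let $\Gamma_0$ be a path component of $\Gamma$. Let $\Gamma_N$ be the component obtained from it by $N$ graftings, and put $\HHH_N=\HHH\cap\Gamma_N$.

\begin{corollary}\label{limit}
For every finite complex $S$, inclusion and grafting induce isomorphisms
$$\varinjlim_N\,[S,\HHH_N]\simeq[S,\Gamma_0],\qquad
\varinjlim_N H_*(\HHH_N;\ZZ)\simeq H_*(\Gamma_0;\ZZ).$$
\end{corollary}

\begin{theorem}[Approximation]\label{runge}
Let $L\subsetneq X$ be compact and let $\Phi$ be a holomorphic section of $\pi$ over a neighbourhood of $L$. Then $\Phi$ is a uniform limit on $L$ of algebraic sections over $X$. These can be chosen to agree with $\Phi$ to any given order at finitely many given points of $L$.
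\end{theorem}

The proof imitates the classical proof of Runge's theorem. There one writes a smooth function $f$ as the Cauchy transform of $\db f$, and replaces the integral by a Riemann sum on a grid of mesh $h$. This gives a meromorphic function with residues of order $h^2$. Seen from a distance, a small rational bubble looks like a simple pole, and rational connectedness allows its residue to point in any direction. So we put a bubble in each cell of the grid and treat the residues as unknowns. In a family the bubbles cannot be chosen continuously over all of $S$. We therefore keep a stock of them near $x_0$, and send each one to its cell only for those parameters for which it is needed.

\section{A family of rational curves}\label{teeth}

\subsection{Charts}
Fix a Hermitian metric on $T$. For each point $y$ at which $\pi$ is a submersion, choose a holomorphic map $\zeta_y$ from a neighbourhood of $y$ in $\FFF$ to $T_y$. We require that it depend smoothly on $y$, that $\zeta_y(y)=0$, and that its derivative at $y$ be the identity on $T_y$. Such families exist locally, and they can be patched by a partition of unity in $y$.

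If $z$ is a coordinate at $x=\pi(y)$, then $(z-z(x),\zeta_y)$ is a chart centred at $y$. It identifies a neighbourhood $\UUU_y$ of $y$ with the product of a disc and a ball, whose radii we choose to be continuous in $y$.

\subsection{The family}
Let $w$ be the affine coordinate of $\PP^1$.

\begin{prop}\label{family}
There are a nonempty Zariski open set $X^\circ\subset X$ and a manifold $R$ of holomorphic maps $\varphi$ from $\PP^1$ to fibres of $\pi$ such that:
\begin{enumerate}
\item $\ev:\varphi\mapsto\varphi(0)$ is a submersion of $R$ onto $\pi^{-1}(X^\circ)$ with connected fibres;
\item each $\varphi\in R$ satisfies $d\varphi(0)=0$ and $H^1(\PP^1,\varphi^*T(-2))=0$, and maps $\{|w|\leq1\}$ into $\UUU_{\varphi(0)}$;
\item for each $y$, the curves in $\ev^{-1}(y)$ sweep out a Zariski dense subset of the fibre through $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the stable maps of genus $0$ with one marked point, with image in a smooth fibre, for which $T$ is ample on each noncontracted component. They form an open substack $\MMM$ of the stack of stable maps. The pullback of $T$ to such a curve, twisted down by the marked point, has no $H^1$. Hence the evaluation map of $\MMM$ is smooth, and the curves with irreducible domain are dense in each of its fibres (see \cite[II.7]{Ko1} and \cite{FP}). Moving the marked point does not change the connected component of $\MMM$. For $M\subset\MMM$ we write $M_y$ for the fibre over $y$.

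\emph{Step 1. After shrinking the base, some connected component $M$ of $\MMM$ has $M_y$ nonempty for all $y$ and connected for general $y$.} We use a device of Koll\'ar \cite{Ko2}. The evaluation map is open and hits every point of every smooth fibre, so finitely many components $M^1,\dots,M^k$ already do so. Over a dense Zariski open set $\mathcal G\subset\FFF$, the connected components of the fibres of $\bigsqcup M^i$ form a finite covering space.

For $y\in\mathcal G$ take one curve from each of these components over $y$. Attach them all to a contracted $\PP^1$ which carries the marked point, and stabilise. The choices form a connected set, so they single out one component of $\MMM_y$, continuously in $y$. Let $M$ be the component of $\MMM$ containing all of these. Over a dense Zariski open set, the components of the $M_y$ form a connected covering which has a section. So after shrinking $\mathcal G$, the fibre $M_y$ is connected for $y\in\mathcal G$.

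Let $X^\circ$ be the set of points of $\pi(\mathcal G)$ at which $z$ is a coordinate, and let $y$ lie over $X^\circ$. Some $M^i_y$ contains an irreducible curve $\psi$. As $\psi$ is very free, we can deform it with $y$ fixed so that it passes through a point $y'\in\mathcal G$. Marked at $y'$, it can serve as one of the curves in the construction above at $y'$. Moving the marked point of the resulting curve back to $y$ gives a point of $M_y$.

\emph{Step 2. All fibres can be made connected.} For $y$ over $X^\circ$ consider the curves $\psi\cup\psi'$, where $\psi\in M_y$ is irreducible and $\psi'\in M$ is attached by its marked point to an unmarked point of $\psi$. We claim that they all lie in one component $M'_y$ of $\MMM_y$.

Let $\psi$ vary in one component of $M_y$. The choices of $\psi$ and of the attaching point form an irreducible family, and the attaching point generically maps to $\mathcal G$. The curves $\psi\cup\psi'$ form a family which is smooth over this one, with connected general fibre, so it is connected. Now let $\psi_1,\psi_2\in M_y$ be any two irreducible curves, and attach both to a contracted component carrying the marked point. The result is a limit of curves $\psi_1\cup\psi'$, as the attaching point tends to the marked point and $\psi'$ tends to $\psi_2$. By symmetry it is also a limit of curves $\psi_2\cup\psi'$. This proves the claim.

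The curves $\psi\cup\psi'$ can locally be chosen continuously in $y$, and the evaluation map is a submersion. Therefore $M'=\bigcup_yM'_y$ is open in $\MMM$.

\emph{Step 3.} Take the maps $\psi:\PP^1\to\FFF$ which, marked at $0$, belong to $M'$ and send the closed unit disc into $\UUU_{\psi(0)}$. The last condition does not disconnect the fibres, since any compact family can be made to satisfy it by rescaling $w$. Let $R$ consist of the maps $\varphi(w)=\psi(w^2)$. Then (1) holds by Step 2, and (2) and (3) hold because $\psi$ is very free.
\end{proof}

If $\FFF=X\times Y$ we do the construction in $Y$, and $X^\circ$ is the set where $z$ is a coordinate.

\begin{lemma}\label{arc}
Any two germs at $y$ of continuous sections of $\ev$ are homotopic. Every embedded arc in $\pi^{-1}(X^\circ)$ has a neighbourhood over which $\ev$ has a continuous section.
\end{lemma}

\begin{proof}
Join the values of the two germs by a path in $\ev^{-1}(y)$. Near a compact subset of one of its fibres a submersion is a product, and this gives the homotopy. For the second claim, divide the arc into pieces near which there are local sections. At each junction use the homotopy to pass from one section to the next, with the parameter of the arc, extended continuously to a neighbourhood, as time.
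\end{proof}

\section{Sections with bubbles}\label{combs}

\subsection{One bubble}
Let $\varphi\in R$, $y=\varphi(0)$ and $x=\pi(y)$. Fix $0<\varsigma<1$. Let $\mathcal O^\infty$ be the Banach space of bounded holomorphic maps from the unit disc to $T_y$.

\begin{lemma}\label{bubble}
There is a continuous function $\epsilon:R\to(0,1/10)$ with the following property. Let $0\leq r\leq\epsilon(\varphi)$, and let $t\in\CC$, $\xi\in\mathcal O^\infty$ and $v\in T_y$ have norm less than $4\epsilon(\varphi)$. Then there are holomorphic maps
$$\eta:\{|w|\leq1\}\to T_y,\qquad \hat\varphi:\{|w|\geq1\}\cup\{\infty\}\to\FFF,$$
of class $C^\varsigma$ up to the boundary, such that $\eta(0)=0$, $\eta'(0)=v$ and
\begin{equation}\label{match}
z\circ\pi\circ\hat\varphi=z(x)+rt/w,\qquad
\zeta_y\circ\hat\varphi=\xi(t/w)+\eta(w)\ \text{ on }|w|=1.
\end{equation}
They are holomorphic in $(t,\xi,v)$ and, together with their derivatives, continuous in all the data. They are bounded locally uniformly in $\varphi$. At $(t,\xi,v)=0$ they equal $\zeta_y\circ\varphi$ and $\varphi$.
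\end{lemma}

\begin{proof}
The holomorphic maps of class $C^\varsigma$ from a closed disc to a complex manifold form a complex Banach manifold. Its tangent vectors are the holomorphic sections of the pulled back tangent bundle \cite{Fo1}. Composition with $\pi$ is a submersion near $\varphi$, so the first equation defines submanifolds depending holomorphically on $rt$.

At $(t,\xi,v)=0$ the stated maps solve (\ref{match}), because $d\varphi(0)=0$. The linearisation of the second equation there sends $(\dot\varphi,\dot\eta)$ to $d\zeta_y(\dot\varphi)-\dot\eta$ on the unit circle. Here $\dot\varphi$ is a section of $\varphi^*T$ over the outer disc, and $\dot\eta$ vanishes to second order at $0$. This is the \v Cech differential of $\varphi^*T(-2)$ for the two closed discs. It is onto by Proposition \ref{family}(2). Its kernel $H^0(\varphi^*T(-2))$ has locally constant dimension, and an element of the kernel is determined by $\dot\eta$.

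Impose in addition that $\eta-\zeta_y\circ\varphi-vw$ be $L^2$-orthogonal on the circle to all such $\dot\eta$. This condition is complex linear and continuous in $\varphi$, and it makes the linearisation invertible. The implicit function theorem gives locally unique solutions, and by uniqueness these agree as $\varphi$ varies.
\end{proof}

We take $\epsilon$ small enough for all the formulas of this section to take values in $\UUU_y$. For $r>0$ put $Z=(z-z(x))/r$ and $P(Z)=\eta(t/Z)$. If $t\neq0$, the formulas
\begin{equation}\label{disc}
\zeta_y=\xi(Z)+P(Z)\ \text{ for }|t|\leq|Z|<1,\qquad
\hat\varphi(t/Z)\ \text{ for }|Z|\leq|t|
\end{equation}
define a section of $\pi$ over $|Z|<1$. It is continuous by (\ref{match}), and hence holomorphic. Since $\eta(0)=0$ and $\eta'(0)=v$, on $|Z|\geq1/2$ we have
\begin{equation}\label{pole}
P(Z)=\frac{tv}{Z}+t^2q(Z).
\end{equation}
By the Cauchy estimates, $q$ and its first derivatives in $(\xi,v)$ are uniformly bounded when $\varphi$ stays in a compact set and $|t|,\|\xi\|,|v|\leq2\epsilon(\varphi)$.

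\subsection{Combs}
Fix $p>2$. Let $\BBB$ be the space of sections $u$ of class $L^p_1$ which satisfy the following condition at each $b\in B$: in the chart $\zeta_{\Phi_b(b)}$, the difference $u-\Phi_b$ is a local equation of $D$ times an $L^p_1$ function. This is a Banach manifold with tangent spaces $L^p_1(u^*T(-D))$. The antilinear part $\db u$ of $du$ is an $L^p$ form with values in $u^*T(-D)$.

\begin{definition}
A \emph{comb} is a section $u\in\BBB$ together with finitely many \emph{teeth} $(\varphi_j,r_j,t_j,v_j)$. Here $\varphi_j\in R$, $r_j>0$, $t_j\geq0$ and $v_j\in T_{y_j}$, where $y_j=\varphi_j(0)$. Put $x_j=\pi(y_j)$ and $Z_j=(z-z(x_j))/r_j$. We require that the discs $\Delta_j=\{|Z_j|\leq2\}$ be disjoint and miss $B'$, and that $u(\Delta_j)\subset\UUU_{y_j}$. Writing $U_j=\zeta_{y_j}\circ u$, we also require that $r_j$, $t_j$, $|v_j|$ and $\sup_{\Delta_j}|U_j|$ be less than $\epsilon(\varphi_j)$.
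\end{definition}

Let $\xi_j$ be the Cauchy integral of $U_j$ over $|Z_j|=2$. On $|Z_j|<1$ it is bounded by $2\sup|U_j|$. Let $P_j$ be the function which Lemma \ref{bubble} gives for $(\varphi_j,r_j,t_j,\xi_j,v_j)$. Fix a smooth function $\chi(Z)\in[0,1]$ which equals $0$ for $|Z|\leq1/2$ and $1$ for $|Z|\geq3/4$. The comb is a \emph{solution} if
\begin{equation}\label{model}
\db u=0\ \text{ outside }\bigcup\Delta_j,\qquad
\db U_j=P_j\,\db\chi(Z_j)\ \text{ on }\Delta_j.
\end{equation}
A solution is \emph{regular} if the linearisation of (\ref{model}) in the variables $(u,v)$ is onto. A tooth with $t_j=0$ has $P_j=0$ and does not affect the equation. So if all the $t_j$ vanish, the comb is a regular solution exactly when $u\in\HHH$.

A tooth with $t_j>0$ can be \emph{realised}. This means that we replace $u$ on $|Z_j|\leq t_j$ by $\hat\varphi_j(t_j/Z_j)$, replace $U_j$ on $t_j\leq|Z_j|\leq1$ by
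$$\xi_j+P_j+\chi\cdot(U_j-\xi_j-\chi P_j),$$
and forget the tooth. The result is a comb with one tooth fewer, and it depends continuously on the original one.

\begin{lemma}\label{realise}
Realising a tooth sends solutions to solutions and regular solutions to regular solutions. In particular, realising all the teeth of a regular solution gives an element of $\HHH$.
\end{lemma}

\begin{proof}
For a solution, $U_j-\chi P_j$ is holomorphic on $\Delta_j$. The Cauchy integral of $P_j$ vanishes, so $U_j=\xi_j+\chi P_j$. The new section is therefore (\ref{disc}) on $|Z_j|<1$, and it equals $u$ on $|Z_j|\geq3/4$. Hence it is holomorphic on $\Delta_j$.

Now let $\theta$ be a right hand side for the new linearised equation. Near $\Delta_j$ that equation is the $\db$-equation of a holomorphic vector bundle. By solving it there and cutting off, we may assume that $\theta=0$ on $\Delta_j$. Let $(\dot u,\dot v)$ solve the old linearised equation with right hand side $\theta$. As before, $\dot U_j=\dot\xi_j+\chi\dot P_j$. The derivative of the realisation in the direction $(\dot u,\dot v)$ then equals $\dot u$ on $|Z_j|\geq3/4$. On $|Z_j|<1$ it is the derivative of the holomorphic family (\ref{disc}). So it solves the new equation.
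\end{proof}

\begin{lemma}\label{perturb}
Consider a continuous family of combs with $N$ teeth, parametrised by a compact metric space $W$, whose members over a closed set $W_0$ are regular solutions. For small $\delta>0$ it extends to a family over $W\times[0,\delta]^N$ such that:
\begin{itemize}
\item at $(t'_1,\dots,t'_N)$ each $t_j$ is replaced by $t_j+t_j'$, while $\varphi_j$ and $r_j$ are unchanged;
\item the members over $W_0\times[0,\delta]^N$ are regular solutions.
\end{itemize}
After decreasing $\delta$, any two such extensions are homotopic through such extensions.
\end{lemma}

\begin{proof}
The equation is of class $C^1$ in $(u,v)$. Both it and its derivative are continuous in the remaining data. This remains true when the discs move, because $\xi_j$ depends on $u$ through the compact inclusion $L^p_1\subset C^0$.

A partition of unity gives a continuous right inverse of the linearisation over $W_0$. By the implicit function theorem, for small $t'$ the nearby solutions form a graph over a neighbourhood of zero in the kernel bundle. Take the solutions which correspond to the zero section. They differ from the given combs by corrections which vanish at $t'=0$. Extend these corrections continuously over $W$, keeping them zero at $t'=0$. Regularity is an open condition, so this is the required extension. Two extensions are joined over $W_0$ by linear interpolation in the kernel bundle, and the interpolation extends over $W$ in the same way.
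\end{proof}

\subsection{Definition of grafting}\label{defgraft}
Call a family of sections \emph{prepared} if it consists of smooth sections in $\BBB$, is continuous in the $C^\infty$ topology, and is holomorphic over a fixed neighbourhood of $B'$. A compact family in $\HHH$ is prepared.

\begin{lemma}\label{prepare}
If $f:S\to\Gamma$ is prepared on a subcomplex $S_1$, then it is homotopic relative to $S_1$ to a prepared family.
\end{lemma}

\begin{proof}
Using a neighbourhood retraction, we may assume that $f$ is prepared on a neighbourhood $S_2$ of $S_1$. Near $b\in B'$ use the chart $\zeta_{f_s(b)}$. Replace $f_s$ by a convex combination of $f_s$ and a holomorphic germ, namely $\Phi_b$ if $b\in B$ and $0$ otherwise. Choose the coefficient of the germ to vanish for $s\in S_1$ and outside a small disc. Near $b$, choose it to depend only on $s$ and to equal $1$ for $s\notin S_2$. Finally smooth the family away from $B'$, using a cutoff in $s$ which vanishes on $S_1$.
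\end{proof}

Let $f:(S,S_0)\to(\Gamma,\HHH)$ be prepared. Choose germs $\rho_1,\dots,\rho_N$ of sections of $\ev$ at $y_0$, distinct points $p_1,\dots,p_N\neq x_0$ close to $x_0$, and a small radius $r$. The sections $f_s$ with the teeth $(\rho_j(f_s(p_j)),r,0,0)$ form a family of combs, and over $S_0$ these are regular solutions. We say that these teeth are \emph{parked}. Apply Lemma \ref{perturb}, set all the $t_j'$ equal to a small positive number, and realise all the teeth. By Lemma \ref{realise} the result is a map of pairs. This is $f\gr N$.

\begin{proof}[Proof of Proposition \ref{graft}]
The configurations of $N$ points in a punctured disc form a connected space, and the germs $\rho_j$ are unique up to homotopy by Lemma \ref{arc}. So any two sets of choices are joined by a homotopy of families of combs with $t=0$. Applying Lemmas \ref{prepare} and \ref{perturb} to homotopies, we see that $f\gr N$ is well defined, homotopy invariant and natural.

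For (1), park $N+N'$ teeth, with the last $N'$ much closer to $x_0$ than the others, and apply Lemma \ref{perturb}. Fix the first $N$ parameters $t_j'$ at a small positive value and realise those teeth. When the other parameters vanish, this gives $f\gr N$ with $N'$ teeth having $t_j=0$. These teeth differ from parked ones only by a small change of $\varphi_j$ and $v_j$, which does not affect the equation. Hence small positive values of the other parameters give $(f\gr N)\gr N'$. The homotopy to $f\gr(N+N')$ is obtained by moving within $(0,\delta]^{N+N'}$.

For (2), deform $f$ so that it equals $\Phi_{x_0}$ near $x_0$. With $S_0=\emptyset$ no correction is needed in Lemma \ref{perturb}, and (\ref{disc}) is the connected sum with the tooth. Connected sum with the oppositely oriented sphere is a homotopy inverse.
\end{proof}

\section{Cancelling $\db$ with many bubbles}\label{cancel}

\subsection{The setting}
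Let $S$ be a compact metric space and let $f_s\in\BBB$ be smooth sections, continuous in $s$ in the $C^\infty$ topology. Put $V_s=f_s^*T$. Let $X_1\subset X\setminus B'$ be a nonempty compact domain with smooth boundary, not necessarily connected.

A \emph{fibre chart} is a continuous family of smooth fibre preserving maps $e_s$ from a neighbourhood of the zero section of $V_s$ to $\FFF$. Each $e_s$ is holomorphic on the fibres, equals $f_s$ on the zero section, and has fibre derivative the identity there. The inverses of local fibre charts can be patched by partitions of unity on $X$.

We assume that \emph{$f_s$ and $e_s$ are holomorphic over a fixed neighbourhood of the closure of $X\setminus X_1$}. Choose $\db$-operators on $V_s$, continuous in $s$, which are the natural ones over that set. We usually drop $s$ from the notation. Since $e$ is holomorphic on the fibres, a small section $\vartheta$ of $V(-D)$ satisfies
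\begin{equation}\label{semilinear}
(de)^{-1}\db\big(e(\vartheta)\big)=\db\vartheta+a(\vartheta).
\end{equation}
Here $de$ is the fibre derivative, and $a$ is a smooth nonlinear bundle map of order zero. It vanishes outside $X_1$, and $a(0)=\db f$.

Fix an integer $n\geq1$, a compact set $R_0\subset R$, a constant $C_0\geq1$ and a continuous function $\tau:S\to[0,1]$ such that
\begin{equation}\label{tau}
\sup_X|\db f_s|\leq C_0\,\tau(s)^2.
\end{equation}

A \emph{grid of mesh $h$} is a partition of $X_1$ into Borel sets $Q_k$ of diameter at most $C_1h$. Each $Q_k$ must contain a disc of radius $h$ for the coordinate $z$, whose centre we call $c_k$. A maximal family of disjoint discs of radius $2h$ in $X_1$ yields such grids for all small $h$, with $C_1$ independent of $h$, and leaves room to move the centres. Put $r=h/(20n)$. Inside the disc of radius $h/2$ about $c_k$ choose $n$ disjoint closed discs $\Delta_j$ of radius $2r$, with centres $x_j$. Here $j=(k,\nu)$ and $1\leq\nu\leq n$.

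Finally, suppose given continuous functions $\omega_j:S\to[0,1]$ with
$$\sum_\nu\omega_{(k,\nu)}^2=1\quad\text{for every }k.$$
For $s$ in the support of $\omega_j$, suppose given curves $\varphi_j(s)\in R_0$, continuous in $s$, with $\varphi_j(s)(0)=f_s(x_j)$.

\begin{prop}\label{many}
There are $\kappa,h_0>0$, independent of the grid and of the $\omega_j$ and $\varphi_j$, with the following property. For $h<h_0$ put $t_j=\kappa h\,\tau\,\omega_j$. Then there are $\vartheta_s\in L^p_1(V_s(-D))$ and $v_j(s)$, continuous in $s$, such that:
\begin{enumerate}
\item the section $e_s(\vartheta_s)$ with the teeth $(\varphi_j,r,t_j,v_j)$ for which $\omega_j(s)>0$ is a solution, and it is regular if $\tau(s)>0$;
\item $v_j=0$ where $\omega_j=0$, and $(\vartheta,v)=0$ where $\tau=0$;
\item $\sup|\vartheta_s|\to0$ as $h\to0$, uniformly in all the data.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. Norms are supremum norms. The letter $C$ denotes constants which are independent of $h$, $\kappa$, $s$, the grid, the $\omega_j$ and the $\varphi_j$.

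\subsection{The linear problem}
Let $\mathcal Y$ be the space of continuous $(0,1)$-forms with values in $V$ which vanish outside $X_1$. Let $\iota$ denote parallel transport between nearby fibres of $V$, for a connection pulled back from $T$. Define
$$Lv=\sum_j\frac{t_j}{r}\,\frac{\chi_{\bar Z}(Z_j)}{Z_j}\,(\iota v_j)\,d\bar z\in\mathcal Y.$$
This is the leading term of the right hand side of (\ref{model}). Stokes' theorem gives $\int(\chi_{\bar Z}/Z)\,dA=\pi r^2$, where $dA$ is the area form of the coordinate $z$.

Suppose that $\tau(s)>0$. For $\alpha=\alpha_0\,d\bar z\in\mathcal Y$ and $j=(k,\nu)$ define the \emph{residues}
$$(\mathsf A\alpha)_j=-\frac{\omega_j}{\pi\kappa h\tau r}\int_{Q_k}\iota\alpha_0\,dA\in V_{x_j},$$
and put $J\alpha=\alpha+L\mathsf A\alpha$. The operator $L\mathsf A$ does not involve $\kappa$ or $\tau$. Since $Q_k$ has area at most $Ch^2$,
\begin{equation}\label{bounds}
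|\mathsf A\alpha|\leq\frac{C}{\kappa\tau}\|\alpha\|,\qquad
\|L\mathsf A\alpha\|\leq C\|\alpha\|.
\end{equation}
Because $\sum_\nu\omega_{(k,\nu)}^2=1$, the integral of $J\alpha$ over each cell vanishes, up to an error $Ch^3\|\alpha\|$ which comes from $\iota$. So for every $C^1$ test form $\theta$,
\begin{equation}\label{weak}
\Big|\int_X\la J\alpha,\theta\ra\Big|\leq Ch\,\|\alpha\|\,\|\theta\|_{C^1}.
\end{equation}

Every class in $H^1(X,V(-D))$ has a representative supported in a given disc of $X_1$. Hence there are a bounded operator $G$ from $L^p$ forms to $L^p_1(V(-D))$, and a finite rank operator $\Pi$ from $L^p$ forms to $\mathcal Y$, such that
$$\db G=1-\Pi.$$
They can be chosen norm continuous in $s$, first locally and then by a partition of unity on $S$.

As operators from $L^p$ to $C^0$, both $G$ and $\Pi$ are compact. By (\ref{bounds}) and (\ref{weak}), if $h\to0$ and $\alpha$ stays bounded, then $J\alpha\to0$ weakly in $L^p$. Since $S$ is compact, it follows that
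\begin{equation}\label{small}
\|GJ\alpha\|+\|\Pi J\alpha\|\leq o_h\|\alpha\|,
\end{equation}
where $o_h\to0$ as $h\to0$, uniformly in all the data.

\subsection{The nonlinear problem}
By (\ref{semilinear}) and (\ref{pole}), equation (\ref{model}) for $u=e(\vartheta)$ reads
\begin{equation}\label{full}
\db\vartheta+a(\vartheta)=Lv+\mathcal N(\vartheta,v).
\end{equation}
The term $\mathcal N$ is supported in the discs, and on $\Delta_j$ it is
$$\mathcal N=\frac{\chi_{\bar Z}}{r}\Big((\Theta_j-\iota)\frac{t_jv_j}{Z_j}+\Theta_j\,t_j^2q_j\Big)d\bar z.$$
Here $\Theta_j=\Theta_j(x,\vartheta(x))$ is the inverse of the fibre derivative of $\zeta_{y_j}\circ e$. It is smooth, with uniformly bounded derivatives, and $\Theta_j(x_j,0)=1$. Thus $|\Theta_j-\iota|\leq C(h+\|\vartheta\|)$.

Where $\tau=0$ we take $(\vartheta,v)=0$. This solves (\ref{full}) by (\ref{tau}). Where $\tau>0$ we look for a solution of the form
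$$\vartheta=GJ\alpha,\qquad v=\mathsf A\alpha,\qquad
\alpha\in\mathcal Y,\quad\|\alpha\|\leq2C_0\tau^2.$$
Then $|v|\leq2CC_0\tau/\kappa$. \emph{We now fix $\kappa$} so large that $|v|<\min_{R_0}\epsilon$. For small $h$ the remaining conditions in the definition of a comb hold, since $r$, $t_j$ and $\|\vartheta\|$ tend to $0$.

We have $\db\vartheta=\alpha+Lv-\Pi J\alpha$. So (\ref{full}) is equivalent to
$$\alpha=\Psi(\alpha):=\Pi J\alpha-a(GJ\alpha)+\mathcal N(GJ\alpha,\mathsf A\alpha).$$
We estimate the derivative of $\Psi$ on the ball $\|\alpha\|\leq2C_0\tau^2$.
\begin{itemize}
\item The first two terms contribute at most $Co_h$, by (\ref{small}).
\item The first part of $\mathcal N$ is the product of $\Theta_j-\iota$ with an expression which is linear in $\alpha$ and bounded by $C\|\alpha\|$. It contributes at most $C(h+o_h)$.
\item The second part of $\mathcal N$ has the factor $t_j^2/r\leq C\kappa^2h\tau^2$. The function $\Theta_jq_j$ has bounded derivatives in $(\vartheta,v)$. By (\ref{bounds}) and (\ref{small}), this part contributes at most $C\kappa^2h\tau^2\big(o_h+1/(\kappa\tau)\big)$.
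\end{itemize}
Also $\|\Psi(0)\|\leq C_0\tau^2+C\kappa^2h\tau^2$. Therefore, for small $h$,
$$\|d\Psi\|\leq\tfrac14,\qquad\|\Psi(0)\|\leq\tfrac32C_0\tau^2.$$
So $\Psi$ is a contraction of the ball and has a unique fixed point.

The fixed point is continuous in $s$ where $\tau>0$. As $\tau\to0$ we have $\alpha=O(\tau^2)$ and $v=O(\tau)$, so $(\vartheta,v)$ is continuous everywhere. Claim (2) holds by construction, and (3) follows from (\ref{small}).

It remains to prove regularity when $\tau>0$. Let $\mathcal D$ be the linearisation of (\ref{full}) at the solution. For $\alpha'\in\mathcal Y$ we have
$$\mathcal D(GJ\alpha',\mathsf A\alpha')=(1-d\Psi)\alpha',$$
so the image of $\mathcal D$ contains $\mathcal Y$. For any $L^p$ form $\theta$, the difference $\mathcal D(G\theta,0)-\theta$ lies in $\mathcal Y$. Hence $\mathcal D$ is onto. This proves Proposition \ref{many}. \qed

\section{Proof of the theorems}\label{proofs}

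\subsection{Proof of Theorem \ref{runge}}
Choose $D$ so that it also contains the prescribed points with the prescribed orders. Let $L_1\neq X$ be a compact neighbourhood of $L$ in the domain of $\Phi$, with smooth boundary missing $B'$. At each point of $B'\setminus L_1$ there is a germ of holomorphic section, by the theorem of Graber, Harris and Starr that $\pi$ has a section \cite{GHS}. Adding small discs around these points to $L_1$, we get a compact set $L_2\supset B'$ and a holomorphic section near $L_2$ which extends $\Phi$. Take the $\Phi_b$ to be its germs.

Let $X_1$ be the closure of $X\setminus L_2$. Over $X_1$ the map $\pi$ is a fibre bundle with simply connected fibre. So our section extends to a smooth section $f$ over $X$ which is holomorphic near $L_2$. A holomorphic section of a submersion over an open Riemann surface has a fibre preserving holomorphic tubular neighbourhood \cite[\S3.3]{Fo2}. Thus $f$ has a fibre chart which is holomorphic near $L_2$.

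Apply Proposition \ref{many} with $S$ a point, $n=1$ and $\tau=\omega_j=1$. For $R_0$ take any compact set with $\ev(R_0)\supset f(X_1)$. All the $t_j$ are positive, so we can realise all the teeth. We obtain a holomorphic, hence algebraic, section with the prescribed jets. On $L$ it equals $e(\vartheta)$, and this tends to $\Phi$ as $h\to0$. \qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{prepare} we may assume that $f$ is prepared. Let $X_1$ be the complement of small open discs around the points of $B'$. Near $b\in B'$ the chart $\zeta_{f_s(b)}$ gives a holomorphic fibre chart along $f_s$. Elsewhere we use $\zeta_{f_s(x)}^{-1}$ on the fibre over $x$, and we patch. Put
$$\tau(s)^2=\min\big(1,\ \sup|\db f_s|+\operatorname{dist}(s,S_0)\big),$$
with $\tau=1$ if $S_0$ is empty. Then (\ref{tau}) holds for some $C_0$, and $\tau$ vanishes exactly on $S_0$.

\subsubsection{Finitely many kinds of teeth}
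Put a complete Riemannian metric on $X\setminus(B'\setminus\{x_0\})$. Let $\mathcal P$ be the compact space of minimising geodesics from $x_0$ to points of $X_1$. For $(s,\gamma)\in S\times\mathcal P$, Lemma \ref{arc} gives a section of $\ev$ near the embedded arc $f_s(\gamma)$. By compactness there are
\begin{itemize}
\item a cover of $S\times\mathcal P$ by nonempty open sets $W_1,\dots,W_n$,
\item continuous sections $\rho_\nu:O_\nu\to R$ of $\ev$, with images in a compact set $R_0$,
\item a number $d>0$,
\end{itemize}
such that $f_s$ maps the $d$-neighbourhood of $\gamma$ into $O_\nu$ whenever $(s,\gamma)\in W_\nu$. In particular each $O_\nu$ contains $y_0$.

Choose continuous functions $\omega_\nu,\lambda_\nu:S\times\mathcal P\to[0,1]$, supported in $W_\nu$, with $\sum\omega_\nu^2=1$ and with $\lambda_\nu=1$ on the support of $\omega_\nu$. Note that $n$ and $R_0$ have been fixed before $h$.

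\subsubsection{Routes}
Take a grid of small mesh $h$, and choose $\gamma_k\in\mathcal P$ ending at $c_k$. After moving the centres slightly, we may assume that these geodesics leave $x_0$ in different directions. Being minimising, they then meet only at $x_0$.

A very small disc about $c_k$ meets none of the other geodesics. Expand it to the disc of radius $h/2$, by a homeomorphism supported in the disc of radius $h$. Do this for every $k$. Then replace the image of $\gamma_k$ by $n$ parallel copies, continue these disjointly to the points $x_{(k,\nu)}$, and remove a short piece of each near $x_0$.

We obtain pairwise disjoint arcs $\gamma_j:[0,1]\to X\setminus B'$, for $j=(k,\nu)$. The arc $\gamma_j$ starts at a point $p_j$ as close to $x_0$ as we wish and ends at $x_j$. It misses all the discs $\Delta_{j'}$ with $j'\neq j$. If $h$ is small, it lies in the $d$-neighbourhood of $\gamma_k$.

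Choose $0<r'<r$ so small that discs of radius $2r'$ centred on different arcs are disjoint, and such that those centred on $\gamma_j$ miss $B'$ and the $\Delta_{j'}$ with $j'\neq j$. Put
$$\omega_j(s)=\omega_\nu(s,\gamma_k),\qquad\lambda_j(s)=\lambda_\nu(s,\gamma_k).$$
Let $N$ be the number of indices $j$.

\subsubsection{The homotopy}
We define a family of combs with $N$ teeth, parametrised by $(s,l)\in S\times[0,2]$.

For $0\leq l\leq1$ the section is $f_s$, and $t_j=0$, $v_j=0$. Write $m=l\lambda_j(s)$. As $m$ goes from $0$ to $1/2$, the $j$-th tooth travels with radius $r'$ along the arc, being centred at $x=\gamma_j(2m)$. As $m$ goes from $1/2$ to $1$, it stays at $x=x_j$ and its radius grows from $r'$ to $r$. Its curve is always $\rho_\nu(f_s(x))$. This is defined: if $\lambda_j(s)>0$ then $(s,\gamma_k)\in W_\nu$, and otherwise the tooth remains at $p_j$. The discs are always disjoint.

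At $l=0$ all the teeth are parked. At $l=1$, each tooth with $s$ in the support of $\omega_j$ is centred at $x_j$ and has radius $r$. Let $(\vartheta_s,v(s),t(s))$ be given by Proposition \ref{many}. For $1\leq l\leq2$ keep the curves and radii fixed, and use the section and parameters
$$e_s\big((l-1)\vartheta_s\big),\qquad(l-1)v_j(s),\qquad(l-1)t_j(s).$$
The teeth with $\omega_j(s)=0$ keep $t_j=0$ and $v_j=0$, wherever they are. By Proposition \ref{many}(3), all these data are combs if $h$ is small.

Put $W_0=(S_0\times[0,2])\cup(S\times\{2\})$. Over $S_0\times[0,2]$ the section is $f_s\in\HHH$ and all the $t_j$ vanish. Over $(S\setminus S_0)\times\{2\}$, Proposition \ref{many}(1) applies. So all the combs over $W_0$ are regular solutions.

Apply Lemma \ref{perturb}, add a small positive number to every $t_j$, and realise all the teeth. We get a map $S\times[0,2]\to\Gamma$ which sends $W_0$ into $\HHH$. Its restriction to $l=0$ is $f\gr N$ by definition. This proves the theorem for this $N$. Larger values follow from Proposition \ref{graft}(1). \qed

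\subsection{Proof of Corollary \ref{limit}}
By Proposition \ref{graft}(2), grafting identifies $[S,\Gamma_N]$ with $[S,\Gamma_{N+1}]$, and likewise the homology groups. Theorem \ref{main} for $(S,\emptyset)$ gives the surjectivity of the first map. For $(S\times[0,1],S\times\{0,1\})$ it gives the injectivity. Every class in $H_*(\Gamma_N,\HHH_N)$ comes from a finite CW pair, so it dies after enough graftings. The second isomorphism follows from the long exact sequence. \qed

\section{Example: curves on rationally connected varieties}\label{cycles}

\subsection{Rational curves and one-cycles}
Let $Y$ be a rationally connected projective manifold of positive dimension. Take $X=\PP^1$, $\FFF=\PP^1\times Y$ and $D=x_0$. Then $\Gamma=\Omega^2Y$, and $\HHH$ is the space of based free maps $\PP^1\to Y$. Since $Y$ is simply connected, $\pi_0(\Gamma)=H_2(Y;\ZZ)$. Write $\operatorname{Free}_\alpha(Y)$ for the part of $\HHH$ in the class $\alpha$.

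\begin{theorem}
\begin{enumerate}
\item For every $\alpha\in H_2(Y;\ZZ)$,
$$\varinjlim_NH_*(\operatorname{Free}_{\alpha+N\beta}(Y);\ZZ)\simeq H_*(\Omega^2_\alpha Y;\ZZ).$$
\item Every class in $H_2(Y;\ZZ)$ is the difference of the classes of two free rational curves. In particular the integral Hodge conjecture holds for one-cycles on $Y$.
\item A one-cycle on $Y$ whose class in $H_2(Y;\ZZ)$ vanishes is algebraically equivalent to zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Claim (1) is Corollary \ref{limit}. It shows that for large $N$ both $\alpha+N\beta$ and $N\beta$ are represented by free curves, which gives (2).

For (3) we use the theorem of Tian and Zong \cite{TZ1} that every one-cycle on $Y$ is rationally equivalent to an integral combination of rational curves. Any rational curve deforms to a very free one after enough very free curves have been attached to it \cite[II.7]{Ko1}. Finitely many very free curves can be deformed so as to meet a very free curve through the base point, and the union can then be smoothed. Doing this with the positive and negative parts, we find that our cycle is algebraically equivalent to $C_1-C_2$, where $C_1,C_2\in\HHH$.

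The curves $C_1$ and $C_2$ are homologous, so they lie in the same component of $\Gamma$. By Corollary \ref{limit}, $C_1\gr N$ and $C_2\gr N$ lie in the same component of $\HHH$ for large $N$. They are therefore algebraically equivalent. By (\ref{disc}), as $t\to0$ the cycle $C_i\gr N$ converges to the sum of $C_i$ and $N$ curves of $R$. All the curves of $R$ are algebraically equivalent, since $R$ is connected. Hence $C_1$ and $C_2$ are algebraically equivalent.
\end{proof}

\subsection{Weak approximation}

\begin{theorem}
Let $Y$ be a smooth projective geometrically rationally connected variety over the function field $k=\CC(X)$. Then $Y(k)$ is dense in $\prod_{x\in X}Y(k_x)$, where $k_x$ is the completion of $k$ at $x$.
\end{theorem}

\begin{proof}
We may assume that $\dim Y>0$. Choose a smooth projective model $\pi:\FFF\to X$. A point of $Y(k_x)$ is a formal section at $x$. It passes through a point at which $\pi$ is a submersion, so each of its finite jets is the jet of a holomorphic germ. Apply Theorem \ref{runge} with $L$ a finite set.
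\end{proof}

\section{Example: the vortex equations}\label{vortices}

\subsection{The stability condition}
We return to (\ref{vortex}). Assume that $F$ is a rationally connected projective manifold and that $K$ acts with finite kernel. The complexification $G$ of $K$ acts algebraically on $F$. Fix a connection $A$. It makes $\FFF$ a projective manifold, fibred over $X$ with fibre $F$.

We recall the correspondence of \cite{Mu}. Let $\sigma$ be a holomorphic reduction of $E\times_KG$ to a parabolic subgroup $P$, and let $\chi\neq0$ be an antidominant character of $P$. (From now on $P$ and $\chi$ have this meaning.) The pair $(\sigma,\chi)$ has a degree $\deg(\sigma,\chi)$, and it defines a section $g_{\sigma,\chi}$ of $E\times_Ki\mathfrak k$ which is pointwise conjugate to $\chi$. Put $\lambda(y;s)=\lim_{t\to\infty}\la\mu(e^{its}y),s\ra$ and
$$T^c_\Phi(\sigma,\chi)=\deg(\sigma,\chi)+\int_X\lambda(\Phi;-ig_{\sigma,\chi})+\la i\chi,c\ra\Vol(X).$$
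The pair $(A,\Phi)$ is \emph{$c$-stable} if all these numbers are positive. It is \emph{simple} if no nonzero semisimple infinitesimal complex gauge transformation fixes it. The main theorem of \cite{Mu} states that a simple pair is complex gauge equivalent to a solution of $\Lambda F_A+\mu(\Phi)=c$ if and only if it is $c$-stable.

Put $m(\chi)=\max_F\la\mu,-i\chi\ra$, and consider the following condition, which involves only the holomorphic bundle:
\begin{equation}\label{polytope}
\deg(\sigma,\chi)+\big(m(\chi)+\la i\chi,c\ra\big)\Vol(X)>0\quad\text{for all }(\sigma,\chi).
\end{equation}

\begin{theorem}\label{vortexthm}
There is a simple pair $(A,\Phi)$ which is complex gauge equivalent to a solution of (\ref{vortex}) if and only if (\ref{polytope}) holds. In that case there is an open set $\HHH'\subset\HHH$ consisting of such sections $\Phi$, and Theorem \ref{main} and Corollary \ref{limit} hold with $\HHH'$ in place of $\HHH$.
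\end{theorem}

In particular, if (\ref{polytope}) holds, then the Yang--Mills--Higgs functional attains its topological lower bound in every homotopy class of sections to which a large enough multiple of $\beta$ has been added.

\subsection{Sections in general position are stable}
Fix a very ample line bundle on $\FFF$. By a \emph{hypersurface of degree $d$} we mean the zero set of a nonzero section of its $d$-th power.

\begin{lemma}\label{general}
Assume (\ref{polytope}). There is a $d$ such that $(A,\Phi)$ is simple and $c$-stable whenever $\Phi$ is a holomorphic section lying on no hypersurface of degree $d$.
\end{lemma}

\begin{proof}
An infinitesimal automorphism of $(A,\Phi)$ is a holomorphic section of the adjoint bundle whose vector field on $\FFF$ vanishes along $\Phi$. These vector fields lie in a fixed finite dimensional space, so their zero sets lie on hypersurfaces of bounded degree. For large $d$ the vector field must therefore vanish identically. As the action has finite kernel, the automorphism is zero. So the pair is simple.

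For stability we use two standard facts. First, the set $Z_\chi\subset F$ on which $\lambda(y;-i\chi)<m(\chi)$ is the complement of the open Bia\l ynicki-Birula stratum \cite{BB}. It is a proper closed subvariety, invariant under the parabolic subgroup $P_\chi$ defined by $\chi$. Second, on the Lie algebra of a maximal torus, $\lambda(y;\cdot)$ is the support function of the moment polytope of the orbit closure of $y$ \cite{At}. So it is Lipschitz there, uniformly in $y$.

Suppose that for arbitrarily large $d$ there is a section $\Phi_d$, lying on no hypersurface of degree $d$, with $T^c_{\Phi_d}(\sigma_d,\chi_d)\leq0$ and $|\chi_d|=1$. Since $X$ is a curve, we can refine $\sigma_d$ to a reduction to a fixed Borel subgroup. Passing to a subsequence, we may assume that $\chi_d\to\chi$ in the closed antidominant chamber.

Write $\chi_d$ as a central element plus a nonnegative combination of the antidominant fundamental weights. The degrees of $\sigma_d$ on these weights are bounded below, because the degrees of the subbundles of a fixed vector bundle are bounded above. Since $T^c_{\Phi_d}(\sigma_d,\chi_d)\leq0$ and $\lambda$ is bounded, the degrees on the weights which occur in $\chi$ are also bounded above. Hence $\deg(\sigma_d,\chi)\leq\deg(\sigma_d,\chi_d)+o(1)$. Together with the Lipschitz bound, this gives
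$$T^c_{\Phi_d}(\sigma_d,\chi)\leq o(1).$$

The reductions to $P_\chi$ induced by the $\sigma_d$ have bounded degrees, so they belong to an algebraic family of finite type. The subvarieties of $\FFF$ which they associate to $Z_\chi$ therefore lie on hypersurfaces of bounded degree. For large $d$, the section $\Phi_d$ meets the corresponding subvariety in only finitely many points. Then $T^c_{\Phi_d}(\sigma_d,\chi)$ equals the left hand side of (\ref{polytope}) for $(\sigma_d,\chi)$. This takes only finitely many values, all of them positive, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{vortexthm}}
Since $\lambda(y;-i\chi)\leq m(\chi)$, the existence of a $c$-stable pair implies (\ref{polytope}).

Conversely, assume (\ref{polytope}), and take $d$ as in Lemma \ref{general}. Let $\HHH'$ be the set of sections in $\HHH$ which lie on no hypersurface of degree $d$. These hypersurfaces form a compact projective space. So $\HHH'$ is open, and grafting with small $t_j$ preserves compact families in $\HHH'$. By Lemma \ref{general} and \cite{Mu}, each element of $\HHH'$ gives a solution of (\ref{vortex}).

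We claim that any compact family $f$ in $\HHH$ can be grafted so as to lie in $\HHH'$. By Proposition \ref{family}(3), there are germs $\rho_1,\dots,\rho_k$ of sections of $\ev$ at $y_0$ such that any hypersurface of degree $d$ which contains all the curves $\rho_i(y_0)$ contains their fibre. We choose them so that no nonzero section of the $d$-th power of our line bundle on that fibre vanishes on all of them. By compactness the same then holds at every point $y$ near $y_0$.

Choose distinct points $q_1,\dots,q_l$ near $x_0$, where $l$ exceeds the number of fibres that a hypersurface of degree $d$ can contain. Near each $q_a$ park $k$ teeth, one for each germ $\rho_i$, and graft. Suppose that some grafted section lay on a hypersurface of degree $d$, however close the teeth were to the $q_a$ and however small the $t_j$. In the limit we would get a hypersurface containing all the curves $\rho_i(f_s(q_a))$ for some $s$. It would contain $l$ fibres, which is impossible. This proves the claim.

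Finally, let $f:(S,S_0)\to(\Gamma,\HHH')$ be given. Theorem \ref{main} provides a homotopy starting at $f\gr N$ which sends $(S_0\times[0,1])\cup(S\times\{1\})$ into $\HHH$. Graft this whole homotopy as in the claim. That subset is then sent into $\HHH'$. This proves Theorem \ref{main} for $\HHH'$, and Corollary \ref{limit} follows as before. \qed

\end{document}
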